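\documentclass[11pt]{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prob}{Problem}

\newcommand{\qed}{\hspace*{\fill} \rule{7pt}{7pt}}
\newcommand{\Proof}{\noindent{\bf Proof}\ \ }
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title{Every ordered hexagon has Tur\'an exponent $4/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
How many $1$-entries can an $n\times n$ $0/1$ matrix have if it avoids one prescribed ordering of an even cycle?
Pach and Tardos showed in 2006 that excluding a certain infinite family of cycles leaves $\Theta(n^{4/3})$ such entries,
as in the Szemer\'edi-Trotter Theorem. For a single excluded cycle, the best known upper bounds had exponent $3/2$.
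We prove the following.

\begin{itemize}
\item Each of the six orderings of the hexagon has extremal function $n^{4/3+o(1)}$.
The same holds for every ordered theta graph obtained by bordering a permutation matrix of order at least two.

\item For every odd $k\ge 3$, the standard ordering of the cycle of length $2k$ has extremal function $n^{4/3+o(1)}$.
Thus the exponent in the lower bound of Pach and Tardos is sharp for arbitrarily long cycles.
\end{itemize}

As applications, we determine the Tur\'an exponent of an infinite family of tournaments in the setting of Shapira and Yuster,
and the exponent in the problem of Keszegh and P\'alv\"olgyi on tangencies between doubly-grounded families of curves.
\end{abstract}

\section{Introduction}

A central question in the extremal theory of $0/1$ matrices is how much the Tur\'an number of a bipartite graph can grow when only one
ordering of its vertices is forbidden. Shapira and Yuster \cite{SY} showed that this question is closely tied to a Tur\'an-type
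problem for tournaments. For forests, it is now known that the ordering does not change the exponent.
In this paper we turn to the next case, that of cycles, where the ordering can change the exponent and the problem
meets incidence geometry.

\subsection{A Tur\'an-type problem for ordered cycles}

A {\em pattern} is a nonzero $0/1$ matrix. A $0/1$ matrix $A$ {\em contains} a $k\times l$ pattern $P$ if there are rows
$x_1<\cdots<x_k$ and columns $y_1<\cdots<y_l$ such that $A(x_i,y_j)=1$ whenever $P(i,j)=1$. Otherwise $A$ is {\em $P$-free}.
We write $|A|$ for the number of ones in $A$, and $\ex(n,P)$ for the maximum of $|A|$ over all $P$-free $n\times n$ matrices.
We call $P$ a forest or a cycle if it is the bipartite adjacency matrix of such a graph.

This function was first studied systematically by F\"uredi and Hajnal \cite{FH}. Marcus and Tardos \cite{MT} proved that for every
permutation matrix $\Pi$ there is a constant $c_\Pi\ge 1$ such that
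\begin{equation}\label{eq:MT}
\ex(n,\Pi)\le c_\Pi\, n \qquad \mbox{for all } n\;.
\end{equation}
Pach and Tardos \cite{PT} conjectured that $\ex(n,P)\le n(\log n)^{O(1)}$ for every forest $P$, and an equivalent conjecture about
tournaments was formulated in \cite{SY}. Pettie and Tardos \cite{PeT} refuted it, but Gishboliner and Li \cite{GL} recently proved that
every forest satisfies $\ex(n,P)\le n^{1+o(1)}$.

Cycles behave differently. By the Bondy-Simonovits Theorem \cite{BS}, a graph with no cycle of length $2k$ has $O(n^{1+1/k})$ edges.
In contrast, Pach and Tardos \cite{PT} constructed matrices with $\Omega(n^{4/3})$ ones that avoid an infinite family of cycles, the so-called
positive cycles. They also proved that a matrix avoiding this {\em entire} family has $O(n^{4/3})$ ones, and deduced a new proof of the
$O(n^{4/3})$ bound for unit distances in the plane. Their work leaves the following problem.

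\begin{prob}\label{pr:main}
Determine the exponent of $\ex(n,P)$ when $P$ is a single cycle of length at least six. In particular, is it $4/3$ when $P$ is a hexagon?
\end{prob}

Gy\H{o}ri, Kor\'andi, Methuku, Tomon, Tompkins and Vizer \cite{GKMTTV} obtained the bound $O(n^{4/3})$ when several suitable hexagons are forbidden
simultaneously. Methuku and Tomon \cite{MeT} proved that $\ex(n,P)=O(n^{3/2})$ for a class of cycles that includes the hexagons, and a theorem of
Janzer, Janzer, Magnan and Methuku \cite{JJMM} gives $\ex(n,P)\le n^{3/2+o(1)}$ for all cycles.
As far as we know, no upper bound with exponent below $3/2$ was known for any single cycle.

\subsection{Hexagons and theta patterns}

There are six hexagon patterns, namely the complements of the $3\times 3$ permutation matrices. Our first main result solves
Problem \ref{pr:main} for all of them. Throughout the paper logarithms are base $2$, and for $n\ge4$ we set
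$$
\lambda(n)=(\log n)^{2/3}(\log\log n)^{1/3}\;.
$$

\begin{theorem}\label{t:hexagon}
Every hexagon $P$ satisfies
$$
\Omega(n^{4/3})\le \ex(n,P)\le n^{4/3}\,2^{O(\lambda(n))}\;.
$$
In particular, $\ex(n,P)=n^{4/3+o(1)}$.
\end{theorem}

This is a special case of a result about theta graphs. For a $t\times t$ permutation matrix $\Pi$, let
$$
\Theta_\Pi=\left[\begin{array}{c|ccc} 0&1&\cdots&1\\ \hline 1&&&\\ \vdots&&\Pi&\\ 1&&&\end{array}\right]\;.
$$
The graph of $\Theta_\Pi$ consists of $t$ internally disjoint paths of length three with common ends.
Its unordered Tur\'an number is $O(n^{4/3})$, by a theorem of Faudree and Simonovits \cite{FS}.

\begin{theorem}\label{t:theta}
For every permutation matrix $\Pi$ of order at least two,
$$
\Omega(n^{4/3})\le \ex(n,\Theta_\Pi)\le n^{4/3}\,2^{O(\lambda(n))}\;.
$$
\end{theorem}

Here and below, implicit constants may depend on the forbidden pattern.

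\subsection{Longer cycles}

Let $Z_k$ be the $k\times k$ pattern with ones on the diagonal, directly below the diagonal, and in the upper right corner.
This is the standard matrix of the cycle of length $2k$. See Figure \ref{f:1}.

\begin{theorem}\label{t:long}
For every odd $k\ge3$,
$$
\Omega(n^{4/3})\le \ex(n,Z_k)\le n^{4/3}\,2^{O(\lambda(n))}\;.
$$
\end{theorem}

The lower bound is due to Pach and Tardos \cite{PT}, since $Z_k$ is a positive cycle. It holds because the incidence matrix of
points and lines in the plane, suitably ordered, is $Z_k$-free. Hence, up to a factor $n^{o(1)}$, the Szemer\'edi-Trotter bound \cite{ST}
for $n$ points and $n$ lines follows from the absence of any one of these patterns.
For odd $k\ge5$ the patterns $Z_k$ are, to our knowledge, the first whose exponent is known exactly and differs from that of the underlying graph.

\begin{figure}[ht]
$$
Z_3=\left[\begin{array}{ccc}\bullet&&\bullet\\ \bullet&\bullet&\\ &\bullet&\bullet\end{array}\right]
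\qquad\qquad
Z_5=\left[\begin{array}{ccccc}\bullet&&&&\bullet\\ \bullet&\bullet&&\circ&\\ &\bullet&\bullet&&\\ &&\bullet&\bullet&\\ &&&\bullet&\bullet\end{array}\right]
$$
\caption{The ones of $Z_3$ and $Z_5$ are shown as bullets. Adding a one at the circle turns $Z_5$ into two nested hexagons with a common entry.}\label{f:1}
\end{figure}

\subsection{A closed-walk approach}\label{subsec:approach}

Instead of counting ones, we count closed walks of length six. For a $0/1$ matrix $A$, let
$$
h(A)=\tr\big((AA^\top)^3\big)\;,
$$
and let $\Delta(A)$ be the largest number of ones in a row or a column of $A$.

\begin{definition}[Tame Pattern]\label{d:tame}
A pattern $P$ is {\em tame} if there is a constant $c\ge0$ such that for all $n\ge4$, every $P$-free matrix $A$ with at most $n$ rows and at most
$n$ columns satisfies
$$
h(A)\le 2^{c\lambda(n)}\,|A|\,\Delta(A)^2\;.
$$
\end{definition}

In a graph of girth at least eight, a closed walk of length six only traverses a tree, and so $h(A)=O(|A|\Delta(A)^2)$.
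Thus $P$ is tame if forbidding $P$ restricts closed walks almost as much as forbidding all cycles of length four and six.

\begin{prop}\label{p:tame}
If $P$ is tame, then $\ex(n,P)\le n^{4/3}\,2^{O(\lambda(n))}$.
\end{prop}

We build tame patterns by the following operation, which glues two graphs along an edge.

\begin{definition}[Insertion]\label{d:insert}
Let $P$ and $Q$ be patterns with marked entries $P(a,b)=1$ and $Q(a',b')=1$. To {\em insert} $Q$ into $P$, replace row $a$ of $P$ by a group of
consecutive rows, one for each row of $Q$, replace column $b$ by a group of consecutive columns, one for each column of $Q$, and place $Q$ where the two
groups meet. The unmarked ones of row $a$ go to row $a'$ of the row group, and the unmarked ones of column $b$ go to column $b'$ of the column group.
The remaining ones of $P$ are kept, and all other entries are $0$.
\end{definition}

\begin{theorem}\label{t:tame}
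Let $P$ be a pattern $\Theta_\Pi$, possibly with the order of its rows, its columns, or both reversed. If $Q$ is tame, then every pattern obtained by inserting
$Q$ into $P$ is tame. In particular, taking $Q=[1]$, the pattern $P$ is tame.
\end{theorem}

Informally, the reason is as follows. Suppose that every row and column of an $n\times n$ matrix $A$ has $d$ ones, and cut the rows into $K$ intervals.
If $A$ were random, about a $1/K^2$ fraction of its hexagons would stay inside a single strip. We show that if $A$ is $\Theta_\Pi$-free,
then an $\Omega(1/K)$ fraction of the closed walks survives, in geometric mean over the row cut and the column cut.
Each cut divides the degrees on one side by $K$, and once all degrees are $1$ only $|A|$ closed walks remain.
So $h(A)$ is at most about $d^2|A|=nd^3$. Since $h(A)\ge d^6$, the degree $d$ is at most about $n^{1/3}$.

Cutting a matrix into strips is a standard device in this area; see \cite{MT,MeT}. Applying the Cauchy-Schwarz inequality across the reflections
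of a cycle is familiar from unordered problems; see Conlon and Lee \cite{CL} and Janzer \cite{J}.
The new ingredient is Lemma \ref{l:main}, which combines two such reflections with (\ref{eq:MT}).

\subsection{Further results regarding tournaments and curves}

Let $T_n$ be the transitive tournament on $n$ vertices. Following \cite{SY}, for a tournament $H$ let $t(T_n,H)$ be the least $t$ such that
every digraph formed by adding $t$ edges to $T_n$ contains $H$. If $H$ splits into two transitive sets $L,R$ so that the edges from $R$ to $L$
form a forest, then the reduction of \cite{SY} and the theorem of \cite{GL} give $t(T_n,H)\le n^{1+o(1)}$. When these edges form
disjoint long cycles, the exponent can be exactly $4/3$.

\begin{theorem}\label{t:tournament}
For every odd $k\ge3$ there is a tournament $H$, split into transitive sets $L$ and $R$, such that the edges from $R$ to $L$ form
disjoint undirected cycles of length $2k$, and $t(T_n,H)=n^{4/3+o(1)}$.
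\end{theorem}

Our second application is geometric. A {\em doubly-grounded} family consists of $n$ pairwise disjoint red Jordan arcs and $n$ pairwise disjoint
blue Jordan arcs in a rectangle. Each red arc starts on the left side, each blue arc starts on the right side, and the arcs otherwise lie in the interior.
Arcs of different colors may cross any number of times. They are {\em tangent} if they have exactly one common point and do not cross there.
Keszegh and P\'alv\"olgyi \cite{KP} constructed such families with $\Omega(n^{4/3})$ tangent pairs, and showed that a matching upper bound would follow from
a conjecture on $0/1$ matrices. Theorem \ref{t:hexagon} confirms their exponent unconditionally.

\begin{theorem}\label{t:curves}
A doubly-grounded family has at most $n^{4/3+o(1)}$ tangent pairs.
\end{theorem}

Our argument does not remove the $o(1)$ terms, and it does not cover all cycles. Already the case of $Z_4$ remains open.

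\begin{prob}
Is $\ex(n,P)=O(n^{4/3})$ for every hexagon $P$? Is $\ex(n,P)\le n^{4/3+o(1)}$ for every cycle $P$ of length at least six?
\end{prob}

\subsection{Paper organization}

Section \ref{sec:strips} contains the inequality that compares a matrix with its strips. In Section \ref{sec:tame} we iterate it and prove
Theorem \ref{t:tame}. Proposition \ref{p:tame} and Theorems \ref{t:hexagon}, \ref{t:theta} and \ref{t:long} are proved in Section \ref{sec:ones}.
The two applications are proved in Section \ref{sec:app}.

\section{When a matrix is cut into strips}\label{sec:strips}

For real matrices of the same size we write $\langle U,V\rangle=\tr(U^\top V)$ and $\|U\|^2=\langle U,U\rangle$.
Note that $h(A)=\|AA^\top A\|^2$, and that $h(A)$ is the sum of the sixth powers of the singular values of $A$.
Thus $h^{1/6}$ is a norm, the Schatten $6$-norm, and by convexity
\begin{equation}\label{eq:triangle}
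h(B_1+\cdots+B_m)\le m^5\big(h(B_1)+\cdots+h(B_m)\big)\;.
\end{equation}

A {\em grid} on $A$ is a partition of the rows into intervals $I_1<I_2<\cdots$, together with a partition of the columns into intervals $J_1<J_2<\cdots$.
The {\em row strip} $A_r$ is the submatrix formed by the rows in $I_r$, the {\em column strip} $A^c$ is the submatrix formed by the columns in $J_c$, and the
{\em block} $A_{rc}$ is their intersection. The grid has {\em width} at most $K$ if every column of $A$ has ones in at most $K$ row strips and
every row has ones in at most $K$ column strips. The total number of strips may be much larger than the width.
A copy of a pattern is {\em separated} if no two of its rows, and no two of its columns, lie in the same interval.

\begin{lemma}\label{l:main}
Suppose that $A$ has a grid of width at most $K$ with no separated copy of $\Theta_\Pi$. Set $R=\sum_r h(A_r)$ and $C=\sum_c h(A^c)$. Then
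$$
h(A)\le 108\left(c_\Pi K\sqrt{RC}+R+C\right)\;.
$$
\end{lemma}

\Proof
A {\em walk} from a row $x_0$ to a column $y_0$ is a sequence $(x_0,y,x,y_0)$ with
$$
A(x_0,y)=A(x,y)=A(x,y_0)=1\;.
$$
We allow $x=x_0$ and $y=y_0$. The number of these walks is the $(x_0,y_0)$ entry of $N=AA^\top A$.
A {\em closed walk} is a sequence $(x_0,y,x,y_0,x',y')$ such that $(x_0,y,x,y_0)$ and $(x_0,y',x',y_0)$ are both walks.
There are $\|N\|^2=h(A)$ closed walks.

We first reduce to walks that are oriented like the paths of $\Theta_\Pi$.
Let $N_0(x_0,y_0)$ count the walks $(x_0,y,x,y_0)$ with $x_0\le x$ and $y_0\le y$.
A closed walk can be read cyclically from any of its three row positions and in either direction, so a group of order six acts on the closed walks.
Choosing a reading amounts to choosing which row position plays the role of $x$, and which of its two neighbors plays the role of $y$.
Take $x$ to be a largest row and $y$ to be the larger of its two neighbors, breaking ties arbitrarily. This shows that every orbit contains a closed walk
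with $x_0\le x$ and $y_0\le y$. Hence $\|N\|^2\le 6\langle N_0,N\rangle\le 6\|N_0\|\,\|N\|$, and so
\begin{equation}\label{eq:corner}
h(A)\le 36\,\|N_0\|^2\;.
\end{equation}

Let $N_1$ count the walks in which $x_0$ and $x$ lie in the same interval. Let $N_2$ count those in which $y_0$ and $y$ lie in the same interval.
Let $N_3$ count those in which $x$ lies in a later interval than $x_0$, and $y$ lies in a later interval than $y_0$.
Then $N_0\le N_1+N_2+N_3$ entrywise. The rows of $N_1$ indexed by $I_r$ form the matrix $A_rA_r^\top A_r$, so $\|N_1\|^2=R$.
Similarly $\|N_2\|^2=C$. By (\ref{eq:corner}),
$$
h(A)\le 108\big(R+C+\|N_3\|^2\big)\;.
$$
It remains to prove that $\|N_3\|^2\le c_\Pi K\sqrt{RC}$.

The matrix $N_{rc}=A^cA_{rc}^\top A_r$ counts the walks with $x\in I_r$ and $y\in J_c$.
Fix $x_0$ and $y_0$, and let $W$ be the set of pairs $(r,c)$ such that $I_r$ lies entirely after $x_0$, $J_c$ lies entirely after $y_0$, and $N_{rc}(x_0,y_0)>0$.
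View $W$ as a $0/1$ matrix. If $(r,c)\in W$, then column $y_0$ has a one in $I_r$ and row $x_0$ has a one in $J_c$.
So $W$ has at most $K$ nonzero rows and at most $K$ nonzero columns.

Moreover, $W$ is $\Pi$-free. Otherwise, choose one walk for each $1$-entry of a copy of $\Pi$ in $W$. The middle entries $(x,y)$ of these walks form a
separated copy of $\Pi$ in $A$. Each of its rows has a one in column $y_0$, and each of its columns has a one in row $x_0$. Since $x_0$ and $y_0$ lie in earlier
intervals, we obtain a separated copy of $\Theta_\Pi$, a contradiction.

By (\ref{eq:MT}) we have $|W|\le c_\Pi K$. As $N_3(x_0,y_0)=\sum_{(r,c)\in W}N_{rc}(x_0,y_0)$, applying the Cauchy-Schwarz inequality and summing over
$x_0,y_0$ gives
\begin{equation}\label{eq:few}
\|N_3\|^2\le c_\Pi K\sum_{r,c}\|N_{rc}\|^2\;.
\end{equation}

The last sum counts the closed walks in which $x,x'$ share an interval and $y,y'$ share an interval. We bound it by cutting these closed walks at a different pair of
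opposite vertices. Set $X_r=A_rA_r^\top$ and $Y_c=(A^c)^\top A^c$. Then
$$
\|N_{rc}\|^2=\tr\big(A_{rc}^\top X_rA_{rc}Y_c\big)=\langle X_rA_{rc}\,,\,A_{rc}Y_c\rangle\;.
$$
The blocks $A_{rc}$ with $r$ fixed make up $A_r$, and those with $c$ fixed make up $A^c$. Therefore
$$
\sum_{r,c}\|X_rA_{rc}\|^2=\sum_r\|X_rA_r\|^2=R
\qquad\mbox{and}\qquad
\sum_{r,c}\|A_{rc}Y_c\|^2=\sum_c\|A^cY_c\|^2=C\;.
$$
By the Cauchy-Schwarz inequality, $\sum_{r,c}\|N_{rc}\|^2\le\sqrt{RC}$. Together with (\ref{eq:few}), this proves the lemma.
\qed

\section{Bounding $h(A)$ using grids}\label{sec:tame}

In this section we prove Theorem \ref{t:tame}. To iterate Lemma \ref{l:main} we need a grid of width $O(K)$ that divides the degrees by $K$.
A given matrix need not have one, but it is a sum of a few matrices that do.

\begin{lemma}\label{l:grid}
Let $A$ be a $0/1$ matrix with at most $n$ rows and at most $n$ columns, and let $L=\lceil\log n\rceil+1$. Suppose that each column has at most $p$ ones and each row has at most
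$q$ ones, where $p,q\ge K\ge 1$. Then $A$ is a sum of at most $L^2$ matrices with $0/1$ entries, each having a grid of width at most $2K$ in which
\begin{enumerate}
\item every column has at most $p/K$ ones in each row strip, and
\item every row has at most $q/K$ ones in each column strip.
\end{enumerate}
\end{lemma}

\Proof
Repeated halving gives nested partitions of the rows into intervals, at levels $0,\ldots,L-1$. Level $0$ has a single interval, level $L-1$ consists of singletons,
and every interval has at most two children. Do the same for the columns.
For a $1$-entry $(x,y)$, let $a$ be the least level at which the interval containing $x$ holds at most $p/K$ ones of column $y$.
This level exists because $p/K\ge1$. Similarly, let $b$ be the least level at which the interval containing $y$ holds at most $q/K$ ones of row $x$.
Partition the ones of $A$ according to the pair $(a,b)$.

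Give the class $(a,b)$ the grid formed by the row intervals of level $a$ and the column intervals of level $b$. Properties 1 and 2 hold by construction.
Suppose that $a\ge1$ and that column $y$ has an entry of this class in the row interval $I$. Then the parent of $I$ holds more than $p/K$ ones of column $y$ in $A$.
There are fewer than $K$ such parents at level $a-1$, and so fewer than $2K$ choices for $I$. If $a=0$, there is only one choice.
The same argument applies to the rows, so the width is at most $2K$.
\qed

\medskip

The next lemma deals with the inserted pattern. Its large factor $K^{10}$ will not accumulate during the iteration.

\begin{lemma}\label{l:blocks}
Suppose that every $Q$-free matrix $F$ with at most $n$ rows and at most $n$ columns satisfies $h(F)\le g|F|\Delta(F)^2$.
Let $B$ have at most $n$ rows and at most $n$ columns, and a grid of width at most $K$ all of whose blocks are $Q$-free. Then
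$h(B)\le K^{10}g\,|B|\,\Delta(B)^2$.
\end{lemma}

\Proof
Give the $1$-entry $(x,y)$ the label $(u,v)$ if $x$ lies in the $u$-th row strip in which column $y$ has a one, and $y$ lies in the $v$-th column strip in which row $x$ has a one.
This writes $B$ as a sum of at most $K^2$ matrices. In each such matrix $F$, the ones of any row or column all lie in a single block.
Hence every closed walk of $F$ stays inside one block. Summing the hypothesis over the blocks gives $h(F)\le g|F|\Delta(B)^2$, and the result follows from (\ref{eq:triangle}).
\qed

\medskip

\Proof {\bf (of Theorem \ref{t:tame}):}
Reversing the rows or the columns of a pattern preserves tameness and is compatible with insertion, so we may assume that $P=\Theta_\Pi$.
Let $S$ be the pattern obtained by inserting $Q$ into $P$. Fix $n\ge4$ and an integer $K\ge2$, to be chosen later.
All matrices below have at most $n$ rows and at most $n$ columns. Set $L=\lceil\log n\rceil+1$, and let $g=2^{c\lambda(n)}\ge1$ be the factor given by the tameness of $Q$.

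For integers $i,j\ge0$, let $\mu(i,j)$ be the least nonnegative number such that $h(A)\le\mu(i,j)|A|$ for every $S$-free matrix $A$ with at most $K^i$ ones in each column
and at most $K^j$ ones in each row. If $i=0$, then $AA^\top$ is diagonal and $h(A)$ is the sum of the cubes of the row sums. Together with the symmetric case, this gives
\begin{equation}\label{eq:base}
\mu(0,j)\le K^{2j}\qquad\mbox{and}\qquad\mu(i,0)\le K^{2i}\;.
\end{equation}

Now let $i,j\ge1$, and let $A$ be as in the definition of $\mu(i,j)$. Write $\mu_1=\mu(i-1,j)$ and $\mu_2=\mu(i,j-1)$.
Apply Lemma \ref{l:grid} with $p=K^i$ and $q=K^j$, and let $B$ be one of the resulting matrices, with its grid.
Call a $1$-entry of $B$ a {\em root} if it is the marked entry of a copy of $Q$ lying in a single block of $B$.
Write $B=B'+B''$, where $B'$ consists of the roots.

The matrix $B'$ has no separated copy of $P$. Indeed, the marked entry of such a copy would also be the marked entry of a copy of $Q$ in the same block of $B$.
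The other rows and columns of the copy of $P$ lie outside the two intervals of that block, so the two copies together would form a copy of $S$ in $A$.
The strips of $B'$ are $S$-free and satisfy the degree bounds of Lemma \ref{l:grid}. We may therefore apply Lemma \ref{l:main} to $B'$ with $R\le\mu_1|B|$ and $C\le\mu_2|B|$, obtaining
$$
h(B')\le108\left(2c_\Pi K\sqrt{\mu_1\mu_2}+\mu_1+\mu_2\right)|B|\;.
$$
Every block of $B''$ is $Q$-free, since the marked entry of a copy of $Q$ in it would be a root. By Lemma \ref{l:blocks},
$$
h(B'')\le(2K)^{10}g\,K^{2\max(i,j)}\,|B|\;.
$$
We have written $A$ as a sum of at most $2L^2$ matrices. Setting $D=2^{15}c_\Pi L^{10}$ and $G=gK^{10}$, we get from (\ref{eq:triangle}) that
\begin{equation}\label{eq:rec}
\mu(i,j)\le D\left(K\sqrt{\mu_1\mu_2}+\mu_1+\mu_2+GK^{2\max(i,j)}\right)\;.
\end{equation}

To solve this recurrence, let $f(i,j)=\sqrt{(i-j)^2+i+j}$. We claim that
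\begin{equation}\label{eq:sol}
\mu(i,j)\le G\,(4D)^{i+j}\,K^{\,i+j+f(i,j)}\;.
\end{equation}
We use induction on $i+j$. Since
\begin{equation}\label{eq:max}
2\max(i,j)=i+j+|i-j|\le i+j+f(i,j)\;,
\end{equation}
the cases $i=0$ and $j=0$ follow from (\ref{eq:base}). For $i,j\ge1$, write $f=f(i,j)$, $f_1=f(i-1,j)$ and $f_2=f(i,j-1)$. Then
$$
f_1^2=f^2-2(i-j)\qquad\mbox{and}\qquad f_2^2=f^2+2(i-j)\;.
$$
By concavity of the square root, $(f_1+f_2)/2\le f$. As $|i-j|\le f$, we also have $f_1,f_2\le f+1$.
These inequalities, the induction hypothesis and (\ref{eq:max}) show that each of the four terms inside the parentheses in (\ref{eq:rec}) is at most
$G(4D)^{i+j-1}K^{i+j+f}$. This proves (\ref{eq:sol}).

Finally, let $A$ be any nonzero $S$-free matrix, and set $s=\lceil\log\Delta(A)/\log K\rceil$. Then $\Delta(A)\le K^s\le K\Delta(A)$, so (\ref{eq:sol}) with $i=j=s$ yields
$$
h(A)\le g\,(4D)^{2s}\,K^{12+\sqrt{2s}}\;|A|\,\Delta(A)^2\;.
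$$
Choose $K$ so that $\log K=\lceil(\log n)^{1/3}(\log\log n)^{2/3}\rceil$. Then $s=O\big((\log n/\log\log n)^{2/3}\big)$.
As $\log D=O(\log\log n)$, each of the factors $g$, $(4D)^{2s}$ and $K^{12+\sqrt{2s}}$ is $2^{O(\lambda(n))}$. Hence $S$ is tame.

For the last assertion of the theorem, note that a $[1]$-free matrix is zero. So $[1]$ is tame, and inserting it leaves $P$ unchanged.
\qed

\section{Closed walks vs $1$-entries}\label{sec:ones}

We now pass from $h(A)$ back to $|A|$, and prove the three results on extremal functions.

\medskip

\Proof {\bf (of Proposition \ref{p:tame}):}
Let $A$ be an $n\times n$ $P$-free matrix with $e>0$ ones. Let $g=2^{c\lambda(n)}$ be as in Definition \ref{d:tame}, and let $L=\lceil\log n\rceil+1$.
There are powers of two $p,q$ such that at least $e/L^2$ ones lie both in a row of $A$ with sum in $[q,2q)$ and in a column of $A$ with sum in $[p,2p)$.
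Let $B$ be the submatrix formed by all rows and columns with these sums. It has at most $e/q$ rows and at most $e/p$ columns.
Testing on constant vectors shows that its largest singular value is at least
$$
\frac{|B|}{\sqrt{(e/q)(e/p)}}\ge\frac{\sqrt{pq}}{L^2}\;.
$$
The rest of the argument is symmetric in rows and columns, so assume that $p\ge q$. Since $B$ is $P$-free and $\Delta(B)\le2p$,
$$
\frac{p^3q^3}{L^{12}}\le h(B)\le 4g\,e\,p^2\;.
$$
Thus $q^4\le pq^3\le4gL^{12}e$. On the other hand, $e/L^2\le|B|\le2qn$. Combining the two gives $e^3\le64gL^{20}n^4$, as required.
\qed

\medskip

\Proof {\bf (of Theorems \ref{t:hexagon} and \ref{t:theta}):}
The upper bound in Theorem \ref{t:theta} follows from Theorem \ref{t:tame} and Proposition \ref{p:tame}.
For the lower bound, the graph of $\Theta_\Pi$ contains a hexagon, and there are bipartite graphs with $n$ vertices on each side, $\Omega(n^{4/3})$ edges and
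no hexagon \cite{B}.

Now let $P$ be a hexagon. The zeros in its first and last rows lie in different columns, so one of them is in a corner.
After reversing the rows or the columns if necessary, this is the upper left corner. Then $P=\Theta_\Pi$ for a $2\times2$ permutation matrix $\Pi$,
and Theorem \ref{t:hexagon} follows.
\qed

\medskip

For the lower bound in Theorem \ref{t:long} we recall the geometric argument, in a form that we will use again in the next section.

\begin{lemma}[cf.\ Pach-Tardos \cite{PT}]\label{l:lines}
There are $n\times n$ matrices with $\Omega(n^{4/3})$ ones that are $Z_k$-free for every $k\ge2$. In particular, they have no $2\times2$ submatrix of ones.
\end{lemma}

\Proof
Let $m=\lfloor(n/2)^{1/3}\rfloor$. Take the $2m^3$ points of $\{1,\ldots,m\}\times\{1,\ldots,2m^2\}$ and the $m^3$ lines $y=ax+b$ with integers $1\le a\le m$ and $1\le b\le m^2$.
They have $m^4$ incidences. Form the incidence matrix whose rows are the lines, sorted by slope, and whose columns are the points, sorted by first coordinate.
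Pad it with zeros to size $n\times n$.

A copy of $Z_k$ consists of distinct lines $\ell_1,\ldots,\ell_k$ and distinct points $p_1,\ldots,p_k$, in this order, where $\ell_1$ passes through $p_1$ and $p_k$, and $\ell_i$ passes through
$p_{i-1}$ and $p_i$ for $i\ge2$. No line is vertical, so the first coordinates of the points strictly increase.
Hence the slope of $\ell_1$ is an average, with positive weights, of the slopes of $\ell_2,\ldots,\ell_k$. It is also the smallest of the $k$ slopes, so they are all equal.
But $\ell_1$ and $\ell_2$ are distinct lines through $p_1$, a contradiction.
\qed

\medskip

\Proof {\bf (of Theorem \ref{t:long}):}
By Lemma \ref{l:lines} and Proposition \ref{p:tame}, it suffices to show that $Z_k$ is tame for odd $k\ge3$.
Reversing the rows of $Z_3$ gives $\Theta_\Pi$, where $\Pi$ is the $2\times2$ identity matrix. So Theorem \ref{t:tame} applies with $P=Z_3$, and in particular $Z_3$ is tame.

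Suppose that $Z_k$ is tame. Mark its entry $(1,k)$ and insert it into $Z_3$ at the entry $(2,2)$. The result is a tame $(k+2)\times(k+2)$ pattern.
The outer hexagon contributes the ones
$$
(1,1),\quad(1,k+2),\quad(2,1),\quad(2,k+1),\quad(k+2,k+1),\quad(k+2,k+2)\;.
$$
The inner cycle contributes $(2,k+1)$, the entries $(i,i)$ for $2\le i\le k+1$, and the entries $(i+1,i)$ for $2\le i\le k$.
Deleting the shared entry $(2,k+1)$ leaves exactly $Z_{k+2}$, as in Figure \ref{f:1}.
A pattern contained in a tame pattern is tame, so $Z_{k+2}$ is tame.
\qed

\section{Tournaments and tangencies}\label{sec:app}

The proof of Theorem \ref{t:tournament} follows the reductions of Shapira and Yuster \cite{SY}, including their idea of taking several copies of the
pattern in order to control the embedding.

\medskip

\Proof {\bf (of Theorem \ref{t:tournament}):}
Let $M$ be the block-diagonal matrix with seven blocks equal to $Z_k$. The tournament $H$ has two transitive sets $L=\{\ell_1,\ldots,\ell_{7k}\}$ and
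$R=\{r_1,\ldots,r_{7k}\}$, within which edges point from smaller to larger indices. We put $r_j\to\ell_i$ if $M(i,j)=1$, and $\ell_i\to r_j$ otherwise.
For $1\le s\le7$, let $L_s\subset L$ and $R_s\subset R$ be the vertices of the $s$-th block.

For the upper bound we first use a gluing argument of Keszegh \cite{K}. Let $F_1=Z_k$, and form $F_{m+1}$ by identifying the lower right entry of $F_m$ with the upper left entry of a new copy of $Z_k$.
In an $F_{m+1}$-free matrix, the ones that are the lower right entry of some copy of $F_m$ form a $Z_k$-free matrix, and the other ones form an $F_m$-free matrix.
Hence $\ex(n,F_m)\le m\cdot\ex(n,Z_k)$. The odd-numbered copies of $Z_k$ in $F_{13}$ form $M$, so Theorem \ref{t:long} gives $\ex(n,M)=O(n^{4/3+\epsilon})$ for every fixed $\epsilon>0$.

Suppose that edges are added to $T_n$ without creating $H$. For any two disjoint intervals, the matrix of added edges between them, with rows indexed by the earlier interval, is $M$-free.
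Each added edge joins the two halves of exactly one dyadic interval. So the number of added edges is at most
$$
\sum_{j=0}^{\lceil\log n\rceil-1}\frac{n}{2^j}\,\ex(2^j,M)=O(n^{4/3+\epsilon})\;.
$$

For the lower bound, let $A$ be the matrix of Lemma \ref{l:lines} of order $m=\lfloor n/2\rfloor$. Add to $T_n$ the edge from $m+j$ to $i$ whenever $A(i,j)=1$.
We claim that the resulting digraph is $H$-free. Suppose otherwise. Let $X$ be the set of vertices of $H$ mapped to $\{1,\ldots,m\}$, and let $Y$ be the rest.
Both sets are transitive in $H$ and are embedded in their transitive order. Every edge of $H$ from $Y$ to $X$ corresponds to a one of $A$.
As $A$ is $Z_k$-free, it suffices to find an index $s$ with $L_s\subseteq X$ and $R_s\subseteq Y$.

Every vertex of $L$ points to all but two vertices of $R$. So if $|L\cap Y|\ge2$ and $|R\cap X|\ge6$, then two vertices of $Y$ have two common out-neighbors in $X$.
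This would give a $2\times2$ submatrix of ones in $A$. We are left with two cases.

If $|R\cap X|\le5$, there are $s'<s$ with $R_{s'}\cup R_s\subseteq Y$. Every $\ell\in L_s$ lies in a directed triangle $\ell\to r'\to r\to\ell$ with $r'\in R_{s'}$ and $r\in R_s$.
Since $Y$ is transitive, $L_s\subseteq X$.

If $|L\cap Y|\le1$, there are $s<s'$ with $L_s\cup L_{s'}\subseteq X$. Every $r\in R_s$ lies in a directed triangle $r\to\ell\to\ell'\to r$ with $\ell\in L_s$ and $\ell'\in L_{s'}$.
Since $X$ is transitive, $R_s\subseteq Y$.

In both cases we reach a contradiction, so $t(T_n,H)>|A|=\Omega(n^{4/3})$.
\qed

\medskip

We end with Theorem \ref{t:curves}. The reduction to forbidden submatrices is due to Keszegh and P\'alv\"olgyi \cite{KP}; we include a proof for completeness.

\medskip

\Proof {\bf (of Theorem \ref{t:curves}):}
Order the arcs of each color by their starting points, from bottom to top, and consider the $n\times n$ matrix of tangent pairs.
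By Theorem \ref{t:hexagon}, it suffices to rule out red arcs $r_1<r_2<r_3$ and blue arcs $b_1<b_2<b_3$ for which all six pairs
$$
r_1b_1,\quad r_3b_1,\quad r_3b_2,\quad r_2b_2,\quad r_2b_3,\quad r_1b_3
$$
are tangent. Suppose that such arcs exist. Let $\gamma$ be the arc that follows $r_2$ from the left side to its common point with $b_2$, and then follows $b_2$ back to the right side.
It divides the rectangle into a closed upper part and a closed lower part.

The arc $r_3$ starts above $\gamma$, is disjoint from $r_2$ and does not cross $b_2$. So it stays in the upper part, and for the same reason so does $b_3$.
The arc $r_1$ starts below $\gamma$ and meets $b_3$, so it reaches $\gamma$. Its first point on $\gamma$ lies on $b_2\setminus r_2$.
Similarly, $b_1$ meets $r_3$, and so it has a first point on $\gamma$, which lies on $r_2\setminus b_2$.
These initial pieces of $r_1$ and $b_1$ lie in the lower part, and their four endpoints alternate along its boundary.
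By the Jordan Curve Theorem they meet, and if they meet only once then they cross. This contradicts the tangency of $r_1$ and $b_1$.
\qed

\end{document}
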